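\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\bchi}{\boldsymbol\chi}
\newcommand{\bphi}{\boldsymbol\varphi}
\newcommand{\EE}{\mathcal E}
\newcommand{\II}{\mathcal I}

\theoremstyle{plain}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}

\title[$p$-adic $L$-functions at non-split primes]{On $p$-adic $L$-functions for $\U(n+1)\times\U(n)$ at non-split primes}
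\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct anticyclotomic $p$-adic $L$-functions, and $p$-adic $L$-functions of ordinary families, for definite unitary groups $\U(n+1)\times\U(n)$ of any rank. The primes above $p$ may be split, inert or ramified in the CM extension. The local factors at $p$ and at infinity are computed in closed form, without using Whittaker models.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $E/F$ be a CM extension. For $F=\Q$, Bertolini and Darmon \cite{BD} assembled toric periods on a definite quaternion algebra into an anticyclotomic measure whose square interpolates central $L$-values (see \cite{CH} for higher weight). Their construction works whether or not $p$ splits in $E$.

In higher rank, Waldspurger's formula is replaced by the Ichino--Ikeda formula for $\U(n+1)\times\U(n)$, proved in \cite{BPLZZ} and \cite{BPCZ}. The problem of interpolating it $p$-adically was taken up by Harris \cite{Ha}. For definite groups, anticyclotomic $p$-adic $L$-functions were constructed by Y.~Liu \cite{Liu} and by D.~Liu and Sun \cite{LS}. Hsieh and Yamana \cite{HY} treated Hida families for $n=2$, and Dimitrakopoulou \cite{Di} treated Coleman families. To our knowledge, the interpolation formulas available for $n\geq2$ all rest on the following assumption:
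\begin{enumerate}
\item[(Spl)] The primes of $F$ at which one interpolates are split in $E$.
\end{enumerate}
Under (Spl) the local group is $\GL_{n+1}\times\GL_n$, and the local period is a product of two Rankin--Selberg integrals. These can be evaluated by a local Birch lemma or by the comparison theorem of \cite{LLSS}. At a non-split prime there is no such factorization. The unramified computations (see \cite{NH}, and \cite{KMS}, \cite{Sa}, \cite{WZ} for the method) do not suffice either, because every non-trivial anticyclotomic character is ramified there.

In this article we remove (Spl) for all $n$, all weights and all primes $p$, including $p=2$. We prove:
\begin{itemize}
\item a formula for the local period of ordinary vectors with arbitrary ramification (Theorem \ref{local}),
\item its Archimedean counterpart (Proposition \ref{arch}),
\item an interpolation formula for ordinary families (Theorem \ref{family}),
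\item the existence of the anticyclotomic $p$-adic $L$-function (Theorem \ref{anti}).
\end{itemize}
The last result reads as follows. Let $\pi$ be a tempered automorphic representation with base change $\Pi$. Suppose that $\pi$ is ordinary at $p$ and locally distinguished away from $p$. Then there are a bounded measure $\mathcal L_p(\pi)$ and a constant $\Omega\neq0$ with
\[
\int\omega\,d\mathcal L_p(\pi)=\prod_{v\mid p}\gamma\bigl(\tfrac12,\rho_v^+\otimes\omega_{E,v}\bigr)\cdot\frac{L^{(p)}(\frac12,\Pi\otimes\omega_E)}{\Omega}
\]
for all anticyclotomic characters $\omega$ of $p$-power conductor in the interlacing range. Here $\rho_v^+$ is the half of the local parameter that has positive slopes. This is the shape predicted by Coates and Perrin-Riou \cite{CPR}.

The new work is local and occupies Sections \ref{prelim} and \ref{localsec}. The period of an ordinary vector is governed by the integral over $\U(n)$ of the kernel of the long intertwining operator. We write an element of $\U(n)$ as a quasi-reflection times an element of $\U(n-1)$, as in Neretin's treatment of Hua's integrals \cite{Ne}. This lowers the rank by one, at the cost of an integral over a quadric. A birational substitution turns that integral into two chains of beta integrals. The formula must then be continued to non-unitary characters, such as those of Steinberg representations. We do this by showing that the denominators in Igusa's theorem cannot vanish, for $p$-adic reasons.

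Section \ref{globalsec} contains the global construction, which uses known ideas. An ordinary family defines a bounded distribution on the big Bruhat cell. We prove this by the argument of Spie\ss\ \cite{Sp} and Gehrmann \cite[Section 2.2]{Ge}; see also \cite{Em}. We then integrate a function supported on the open $\U(n)$-orbit. The role of open orbits in $p$-adic interpolation is explained in \cite{Lo} and \cite{LS}.

There are two restrictions. Ordinarity refers to a Borel subgroup, so the group has to be quasi-split above $p$. For general families we also leave the local integrals at the bad primes away from $p$ unevaluated. They are evaluated in the anticyclotomic case.

\bigskip
\textbf{Notation.} We fix an isomorphism $\C\cong\Qb$ and write $|\cdot|_p$ for the resulting $p$-adic absolute value on $\C$. Groups act on functions by right translation. The sign $\doteq$ means equality up to a non-zero constant. This constant may depend on fields, Hermitian spaces, Haar measures, additive characters and level subgroups. It never depends on multiplicative characters, weights or representations.

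\section{Preliminaries on local integrals and unitary groups}\label{prelim}
In this section and the next, $F$ is a finite extension of $\Q_p$ with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field of order $q$. Let $E$ be a quadratic \'etale $F$-algebra with conjugation $x\mapsto\bar x$ and associated character $\eta$ of $F^*$. Put $|x|=|\Nm x|_F$ and $E^1=\ker\Nm$.

For a character $\omega$ of $E^*$ we put
\[
\omega^c(x)=\omega(\bar x),\qquad \omega^+=\omega|\cdot|^{1/2},\qquad[\omega]=\omega|\cdot|^{-1},
\]
and we define $\re\omega$ by $|\omega|=|\cdot|^{\re\omega}$. If $E$ is split, $\re\omega$ has two components, and inequalities are meant for every choice of components. For a character $\omega$ of $E^1$ we put $\omega_E(x)=\omega(x/\bar x)$.

\subsection{Beta integrals}
Fix a non-trivial additive character $\psi$ of $F$ and use self-dual measures. We abbreviate Tate's factors by
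\[
\gamma(\omega)=\gamma(0,\omega,\psi\circ\Tr),\qquad\gamma_F(\omega)=\gamma(0,\omega|_{F^*},\psi).
\]
They satisfy
\begin{equation}\label{gam}
\gamma(\omega)\gamma(\omega^{-1}|\cdot|)=\omega(-1),\qquad\gamma(\omega^c)=\gamma(\omega),\qquad\gamma(\omega\omega^c)\doteq\gamma_F(\omega)\gamma_F(\omega\eta).
\end{equation}
For $0<\re\omega<1$, the Fourier transform of $[\omega]$ is $\omega(-1)\gamma(\omega)^{-1}\omega^{-1}$. This statement and the first identity in \eqref{gam} also hold over $F$. For an $F$-valued function $Q$ we write $\delta_0(Q(x))\,dx$ for the Gelfand--Leray measure on $\{Q=0\}$.

\begin{Lem}\label{beta}
The following integrals converge absolutely.
\begin{enumerate}[(a)]
\item If $\re\alpha>0$, $\re\beta>0$ and $\re\alpha\beta<1$, then for $y\in E^*$
\[
\int_E[\alpha](x)[\beta](y-x)\,dx=\frac{\gamma(\alpha\beta)}{\gamma(\alpha)\gamma(\beta)}[\alpha\beta](y).
\]
\item If $0<\re\xi<1/2$, then $\int_E[\xi](x)\,\delta_0(\Tr x-1)\,dx=\gamma_F(\xi)/\gamma(\xi)$.
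\item If $0<\re\xi<1/2$, then $\int_E[\xi^+](c)\,\delta_0(\Tr c+\Nm c)\,dc=\xi(-1)\gamma(\xi^+)/\gamma_F(\xi)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Convergence is read off from the exponents. Part (a) is the usual beta integral \cite[Chapter 2]{GGPS}.

Let $A$ be the integral in (b). By homogeneity, the push-forward of $[\xi]$ under the trace is $A\,\xi|\cdot|_F^{-1}$. On $F^*$, its Fourier transform is the restriction of the Fourier transform of $[\xi]$. To see this, take a Schwartz function $f$ on $F$ with $\hat f(0)=0$, cut off $f\circ\Tr$ by larger and larger lattices, and use that $\xi^{-1}$ is locally constant on $E^*$. Hence $A/\gamma_F(\xi)=1/\gamma(\xi)$.

The substitution $c=-1/x$ turns (c) into $\xi(-1)$ times the integral (b) for $(\xi^{-1})^+$. Now use \eqref{gam}.
\end{proof}

Let $n\geq1$, and let $\xi_0,\dots,\xi_{n-1}$ be characters of $E^*$ with
\[
1/4>\re\xi_0>\dots>\re\xi_{n-1}>0.
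\]
Put $\xi_n=1$ and $\theta_k=\xi_k/\xi_{k+1}$. For $1\leq k<n$ define
\[
U_k=\begin{cases}\gamma((\xi_0\xi_k^{-1})^+)\,\gamma((\xi_0^c\xi_k)^+)&k\text{ odd},\\
\gamma(\xi_0\xi_k^{-1})^{-1}\gamma(\xi_0^c\xi_k)^{-1}&k\text{ even}.\end{cases}
\]
Put $U_n=\gamma(\xi_0^+)$ for odd $n$ and $U_n=\gamma(\xi_0)^{-1}$ for even $n$. For $c=(c_0,\dots,c_{n-1})\in E^n$ let
\begin{equation}\label{dk}
d_0=c_0,\qquad d_k=d_{k-1}-(-1)^kc_{k-1}c_k,\qquad Q(c)=\Tr d_{n-1}-(-1)^n\Nm c_{n-1}.
\end{equation}

\begin{Lem}\label{chain}
We have, with absolute convergence,
\[
\int_{E^n}\prod_{k=0}^{n-1}[\theta_k^+](d_k)\,\delta_0(Q(c))\,dc\ \doteq\ \prod_{k=0}^{n-1}\xi_k(-1)\cdot\frac{U_1\cdots U_n}{\gamma_F(\xi_0\eta^{n+1})}.
\]
\end{Lem}
\begin{proof}
For $n=1$ this is Lemma \ref{beta}(c). Let $r=\lfloor n/2\rfloor\geq1$. Every integral below lies in the range of Lemma \ref{beta}. Running the computation first for the characters $|\xi_k|$ therefore proves absolute convergence.

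Put $x_0=0$, $y_0=-1$ and
\[
x_j=d_{2j-1}/c_{2j-1},\qquad y_j=1/c_{2j-1}\qquad(1\leq j\leq r).
\]
By \eqref{dk} we have $x_j=d_{2j}y_j+c_{2j}$ and $x_{j+1}=d_{2j}y_{j+1}+c_{2j}$ whenever these terms are defined. Hence, almost everywhere on the quadric,
\[
d_{2j-1}=\frac{x_j}{y_j},\qquad d_{2j-2}=\frac{x_j-x_{j-1}}{y_j-y_{j-1}}.
\]
With the other variables fixed, $x_{j+1}$ is an affine function of $c_{2j}$ of slope $1-y_{j+1}/y_j$. Thus
\[
dc_0\cdots dc_{2r-1}=|y_r|^{-1}\prod_{j=1}^r\frac{dx_j\,dy_j}{|y_j|\,|y_j-y_{j-1}|}.
\]
The factors with $k<2r$, multiplied by this Jacobian, become $|y_r|^{-1}$ times
\[
\prod_{j=1}^r[\theta_{2j-2}^+](x_j-x_{j-1})\,[\theta_{2j-1}^+](x_j)\cdot\prod_{j=1}^r[(\theta_{2j-2}^{-1})^+](y_j-y_{j-1})\,[(\theta_{2j-1}^{-1})^+](y_j).
\]

\emph{The first chain.} Integrate over $x_1,\dots,x_{r-1}$ in this order. At step $j$ the function of $x_j$ alone is $[\xi_0/\xi_{2j}]$. By Lemma \ref{beta}(a), this step contributes
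\begin{equation}\label{xchain}
\frac{\gamma((\xi_0/\xi_{2j+1})^+)}{\gamma(\xi_0/\xi_{2j})\,\gamma(\theta_{2j}^+)}\qquad(1\leq j<r).
\end{equation}
The factor $[\xi_0/\xi_{2r}](x_r)$ remains.

\emph{The middle integral.} Integrate this factor against $|y_r|^{-1}\delta_0(Q)$ over $x_r$. For odd $n$, include the factor $[\xi_{2r}^+](d_{2r})$, where $d_{2r}=(x_r-c_{2r})/y_r$, and integrate over $c_{2r}$ as well. Call the result $M(y_r)$. Rescaling $x_r$ and $c_{2r}$ by $\bar y_r^{-1}$ gives
\[
M(y)=(\xi_0^c\xi_{2r})(y)^{-1}M(1).
\]
For even $n$, Lemma \ref{beta}(b) gives $M(1)=\gamma_F(\xi_0)U_n$. For odd $n$,
\[
M(1)=\iint[\xi_0/\xi_{2r}](c+d)\,[\xi_{2r}^+](d)\,\delta_0(\Tr d+\Nm c)\,dc\,dd.
\]
Substitute $d=cu$ and then $c=\bar uc'$. The variables separate, and parts (a) and (c) of Lemma \ref{beta} give
\begin{align*}
M(1)&=\int[\xi_0^+](c')\,\delta_0(\Tr c'+\Nm c')\,dc'\cdot\int[\xi_0/\xi_{2r}](1+u)\,[\xi_0^c\xi_{2r}](u)\,du\\
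&=\xi_{2r}(-1)\,U_{n-1}U_n\,\gamma(\xi_0\xi_0^c)/\gamma_F(\xi_0).
\end{align*}

\emph{The second chain.} Integrate over $y_r,\dots,y_1$ in this order. When we reach $y_{j+1}$, the function of this variable alone is $[((\xi_0^c\xi_{2j+1})^{-1})^+]$. By Lemma \ref{beta}(a) and \eqref{gam}, the integral equals $(\xi_0^c\xi_{2j})(y_j)^{-1}$ times
\begin{equation}\label{ychain}
\theta_{2j}(-1)\,\frac{\gamma((\xi_0^c\xi_{2j+1})^+)\,\gamma(\theta_{2j}^+)}{\gamma(\xi_0^c\xi_{2j})}\qquad(0\leq j<r).
\end{equation}
At the end we have $(\xi_0^c\xi_0)(y_0)=1$.

The product of all factors \eqref{xchain} and \eqref{ychain} is
\[
\prod_{k<2r}\xi_k(-1)\cdot U_1\cdots U_{2r-1}/\gamma(\xi_0\xi_0^c).
\]
Multiply by $M(1)$ and, for even $n$, use the last identity in \eqref{gam}.
\end{proof}

\subsection{Hermitian spaces and the open orbit}\label{groups}
Hermitian forms are linear in the first variable. Let $V_m$ have an orthogonal basis $e_1,\dots,e_m$ with $\langle e_i,e_i\rangle=\varepsilon_i=(-1)^i$. Put $G_m=\U(V_m)$, so that $G_{m-1}\subset G_m$ is the stabilizer of $e_m$.

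\begin{Lem}\label{normal}
Let $W\subset V$ be non-degenerate Hermitian spaces of ranks $n$ and $n+1$ whose unitary groups are quasi-split. After scaling the form, the pair is isomorphic to $V_n\subset V_{n+1}$.
\end{Lem}
\begin{proof}
This is clear for split $E$, so let $E$ be a field. Scale the form so that $W^\perp$ has a generator $e_{n+1}$ of length $\varepsilon_{n+1}$. Then $W$ contains a vector $e_n$ of length $\varepsilon_n$. For $n=1$ this holds because $V$ is isotropic, and for $n\geq2$ because $W$ is. Let $W'$ be the complement of $e_n$ in $W$. As $V$ is the sum of $W'$ and a hyperbolic plane, $\U(W')$ is quasi-split. Continue with $W'\subset W$.
\end{proof}

For $i\geq2$ put $z_i=e_i+e_{i-1}$ and $z_i^*=\varepsilon_i(e_i-e_{i-1})/2$. These vectors are isotropic, and $\langle z_i^*,z_i\rangle=1$. Let $B_m\subset G_m$ be the Borel subgroup stabilizing the isotropic flag spanned successively by $z_m,z_{m-2},\dots$. Let $w_m\in G_m$ be the involution that exchanges $z_i$ and $z_i^*$ for $i\equiv m\bmod2$ and, if $m$ is odd, sends $e_1$ to $-e_1$. Put
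\[
G=G_{n+1}\times G_n,\qquad B=B_{n+1}\times B_n,\qquad w=(w_{n+1},w_n),\qquad T=B\cap wBw.
\]
Let $H=G_n$ be embedded diagonally in $G$, and let $N$ be the unipotent radical of $wBw$.

For $b\in B$, let $t_i(b)$ be the eigenvalue of the appropriate component of $b$ on the graded piece spanned by $z_i$, or by $e_1$ if $i=1$. Then $(t_1,\dots,t_{n+1})$ identifies $T$ with $E^1\times(E^*)^n$. The modulus character is $\delta_B=\prod_i|t_i|^{i-1}$.

\begin{Lem}\label{open}
We have $B_m\cap B_{m-1}=1$. The sets $B_mB_{m-1}\subset G_m$ and $BH\subset G$ are the $F$-points of dense open subvarieties, and $B\cap H=1$.
\end{Lem}
\begin{proof}
Let $m\geq2$, and suppose that $b\in B_m$ fixes $e_m$. Pairing $bz_m=tz_m$ with $e_m$ gives $t=1$. So $b$ fixes $e_{m-1}$ and lies in $B_{m-2}$. The first claim follows by induction, for points over any $F$-algebra. The rest follows by counting dimensions.
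\end{proof}

\section{Local periods}\label{localsec}
\subsection{Ordinary stabilizations}\label{stab}
Let $\chi=\prod_i\chi_i\circ t_i$ be a smooth character of $T$. Let $I(\chi)$ be the space of smooth functions on $G$ with $f(bg)=\delta_B^{1/2}\chi(b)f(g)$. For any character of $T$ put $\chi^w(t)=\chi(wtw)$ and $\chi^*=(\chi^w)^{-1}$. Thus $\chi_i^*(x)=\chi_i(\bar x)$.

Put $\rho_1=\chi_{1,E}$ and $\rho_j=\chi_j\oplus(\chi_j^c)^{-1}$ for $j\geq2$. Define
\[
\rho^+=\bigoplus_{\substack{i>j\\ i-j\text{ odd}}}\chi_i\otimes\rho_j,\qquad\rho^{\mathrm{ad}}=\bigoplus_{\substack{i>j\\ i-j\text{ even}}}\chi_i\otimes\rho_j^\vee,
\]
where $1\leq j<i\leq n+1$. The \emph{modified Euler factor} is
\begin{equation}\label{euler}
\EE(\chi)=\frac{\gamma(\frac12,\rho^+,\psi\circ\Tr)}{\gamma(0,\rho^{\mathrm{ad}},\psi\circ\Tr)\prod_{i=2}^{n+1}\gamma_F(\chi_i\eta^i)}.
\end{equation}

A \emph{weight} is an algebraic character $\lambda$ of $\Res_{F/\Q_p}T$ over $\Qb$. Let $\mathsf V_\lambda$ be the space of regular functions on $\Res_{F/\Q_p}G$ over $\Qb$ with $f(bg)=\lambda(b)f(g)$. We call $\lambda$ \emph{balanced} if $\mathsf V_\lambda$ has a non-zero $H$-invariant vector. In that case $\lambda^*$ is balanced too, because $\mathsf V_{\lambda^*}\cong\mathsf V_\lambda^\vee$. There are then unique vectors
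\[
P_\lambda\in\mathsf V_\lambda^H\ \text{ with }P_\lambda(1)=1,\qquad\kappa_\lambda\in(\mathsf V_\lambda\otimes\mathsf V_{\lambda^*})^G\ \text{ with }\kappa_\lambda(w,1)=1.
\]

\begin{Def}
Let $\lambda$ be balanced. The character $\chi$ is \emph{ordinary of weight} $\lambda$ if $\lambda\delta_B^{1/2}\chi$ takes values in $p$-adic units. An \emph{ordinary stabilization} of an irreducible smooth representation $\pi$ of $G$ is a non-zero homomorphism $\vartheta\colon I(\chi)\to\pi$ with $\chi$ ordinary.
\end{Def}

Conjugation of matrix entries preserves $B$ and carries $\pi$ to $\pi^\vee$ \cite[Chapter 4]{MVW}. So if $\pi$ has an ordinary stabilization, there is also an ordinary stabilization $\vartheta^*\colon I(\chi^*)\to\pi^\vee$, of weight $\lambda^*$.

\begin{Lem}\label{slopes}
Let $\chi$ be ordinary. Then $\chi$ has trivial stabilizer in the Weyl group. Every factor in the denominator of \eqref{euler} is finite and non-zero, and every factor in the numerator is finite.
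\end{Lem}
\begin{proof}
Each homomorphism $\tau\colon E\to\Qb$ identifies the corresponding base change of $G_m$ with $\GL_m$. Write the infinitesimal character of the corresponding factor of $\mathsf V_\lambda^\vee$, in decreasing order, as
\[
(h_{m,\tau},h_{m-2,\tau},\dots,-h_{m-2,\bar\tau},-h_{m,\bar\tau}).
\]
By the branching law, $\lambda$ is balanced if and only if
\[
h_{n+1,\tau}>h_{n,\bar\tau}>h_{n-1,\tau}>\dots>-h_{n,\tau}>-h_{n+1,\bar\tau}\quad\text{for all }\tau.
\]
Ordinarity means that $|\chi_i(x)|_p=\prod_\tau|\tau x|_p^{h_{i,\tau}}$, where for $i=1$ we use $\chi_{1,E}$ in place of $\chi_1$. Hence every character in \eqref{euler} sends a uniformizer of each field factor to an element of positive valuation. It therefore differs from $1$, $|\cdot|^{1/2}$ and $|\cdot|$ on each factor, which gives the claims on $\gamma$-factors. The same inequalities show that $|\chi|_p$ lies in an open Weyl chamber.
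\end{proof}

We also need smooth analogues of $P_\lambda$ and $\kappa_\lambda$. Fix compact open subgroups $K_H\subset H$ and $K\subset G$. Define $u_\chi\in I(\chi)$ and $k_\chi\in I(\chi)\otimes I(\chi^*)$ by
\[
u_\chi(bh)=\delta_B^{1/2}\chi(b),\qquad k_\chi(bwk,b'k)=\delta_B^{1/2}\chi(b)\,\delta_B^{1/2}\chi^*(b')
\]
for $b,b'\in B$, $h\in K_H$, $k\in K$, and by zero elsewhere. The first is well defined by Lemma \ref{open}, and the second because $\chi^w\chi^*=1$.

\subsection{The integral of the intertwining kernel}
Define a function on the big cell $BwB$ by
\[
\Psi_\chi(bwb')=\delta_B^{1/2}\chi^w(b)\cdot\delta_B^{-1/2}\chi(b').
\]
For a character $\omega$ of $E^1$, the character $\tilde\omega(g)=\omega(\det g_{n+1}/\det g_n)$ of $G$ is trivial on $H$. Each $\chi$ has a unique twist by some $\tilde\omega$ with $\chi_1=1$. We say that $\chi$ lies in the \emph{convergent range} if this twist satisfies
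\[
0<\re\chi_2<\dots<\re\chi_{n+1}<1/4.
\]

\begin{Pro}\label{kernel}
In the convergent range we have, with absolute convergence,
\[
\int_H\Psi_\chi(h)\,dh\ \doteq\ \chi(-1)^{n+1}\EE(\chi).
\]
Here $-1$ denotes the central element $(-1,-1)$ of $G$.
\end{Pro}
\begin{proof}
Twisting by $\tilde\omega$ leaves $\EE(\chi)$ unchanged. It multiplies the left hand side by $\tilde\omega(w)=\omega(-1)^{n+1}$, and it multiplies $\chi(-1)$ by $\omega(-1)$. So we may assume that $\chi_1=1$.

Put $\mu_i=\chi_i|\cdot|^{-(i-1)/2}$. For $g\in G_m$ let $\Delta_{m,j}(g)=\det(\langle gz_a,z_b\rangle)$, where $a$ and $b$ run through $m,m-2,\dots,m-2j+2$. Put $\Delta_{m,0}=1$ and
\[
\Psi_m=\prod_{j=1}^{\lfloor m/2\rfloor}\mu_{m-2j+2}(\Delta_{m,j}/\Delta_{m,j-1}).
\]
Then $\Psi_\chi=\Psi_{n+1}\otimes\Psi_n$, since both sides have the same equivariance and take the value $1$ at $w$. We compute $C_n=\int_{G_n}\Psi_{n+1}\Psi_n$ by induction, starting from $C_0=1$.

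\emph{Step 1: splitting off a quasi-reflection.} The quotient $G_n/G_{n-1}$ is the quadric $\mathcal S=\{u\in V_n\mid\langle u,u\rangle=\varepsilon_n\}$. For $u\in\mathcal S$ put $y=u-e_n$. For almost all $u$ the element $\langle e_n,y\rangle$ is invertible. Then
\[
\sigma_u(x)=x+\frac{\langle x,y\rangle}{\langle e_n,y\rangle}\,y
\]
defines an element of $G_n$ that sends $e_n$ to $u$. We may therefore write $h=\sigma_uh'$ with $h'\in G_{n-1}$ and $dh\doteq du\,dh'$.

Consider the matrix $(\langle\sigma_uh'z_a,z_b\rangle)$ with $a,b\in\{n+1,n-1,\dots\}$. Its first row is $(\langle y,z_b\rangle)_b$. Subtracting multiples of this row turns the other rows into $(\langle h'z_a,z_b\rangle)_b$, whose first entries vanish. Hence $\Delta_{n+1,j}(\sigma_uh')=\langle y,e_n\rangle\Delta_{n-1,j-1}(h')$. It follows that
\[
C_n\doteq\int_{\mathcal S}\mu_{n+1}(\langle y,e_n\rangle)\,J(\sigma_u)\,du,\qquad J(g)=\int_{G_{n-1}}\Psi_{n-1}(h')\Psi_n(gh')\,dh'.
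\]

\emph{Step 2: the function $J$.} For $b\in B_n$ and $b'\in B_{n-1}$, the substitution $h'\mapsto b'^{-1}h'$ gives
\[
J(bb')=C_{n-1}\prod_{i\equiv n}\mu_i^c(t_i(b))^{-1}\prod_{i\not\equiv n}\mu_i^c(t_i(b')),
\]
where $2\leq i\leq n$ and congruences are modulo $2$. The condition $\sigma_u\in B_nB_{n-1}$ is Zariski open on the irreducible variety $\mathcal S$. It holds for $u=ae_n$ with $a\in E^1\setminus\{1\}$ close to $1$, and hence for almost all $u$.

Put $(\,,)=\varepsilon_n\langle\,,\rangle$, $f_0=e_n$ and $f_k=z_{n+1-k}$ for $1\leq k<n$. These vectors form a basis of $V_n$. For even $a$ and odd $b$ we have $(f_a,f_b)=\pm1$ if $b=a\pm1$, and $(f_a,f_b)=0$ otherwise. Put $D_0=1$ and
\[
D_k(g)=\det((gf_a,f_b))/\det((f_a,f_b))\qquad(1\leq k<n).
\]
Here $a$ is even and $b$ is odd. They range over $\{0,\dots,k\}$ for odd $k$ and over $\{1,\dots,k\}$ for even $k$.

The group $B_n$ preserves the flag spanned by $f_1,f_3,\dots$. The group $B_{n-1}$ fixes $f_0$ and preserves the flag spanned by $f_2,f_4,\dots$. So the value of $D_k/D_{k-1}$ at $bb'$ is $\overline{t_{n+1-k}(b)}{}^{-1}$ for odd $k$ and $t_{n+1-k}(b')$ for even $k$.

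For $0\leq k<n$ let $\xi_k=\chi_{n+1-k}$ if $k$ is odd and $\xi_k=\chi^c_{n+1-k}$ if $k$ is even. With $\theta_k$ as in Lemma \ref{chain}, we obtain
\begin{equation}\label{rec}
C_n\doteq C_{n-1}\,\chi_{n+1}(-1)^n\int_{\mathcal S}\prod_{k=0}^{n-1}[\theta_k^+]\bigl((e_n,y)D_k(\sigma_u)\bigr)\,du.
\end{equation}

\emph{Step 3: coordinates on the quadric.} Put $l_k=(f_k,y)$ for even $k$ and $l_k=(y,f_k)$ for odd $k$. Put $c_k=l_k+l_{k-2}+\cdots$ and $c_{-1}=0$. Then $y\mapsto(c_0,\dots,c_{n-1})$ is an $F$-linear isomorphism $V_n\to E^n$.

We have $(\sigma_uf_a,f_b)=(f_a,f_b)+l_al_b/c_0$. The formula for the determinant of a rank one perturbation gives
\[
c_0D_k(\sigma_u)=c_0-(-1)^k\sum_{\substack{1\leq i\leq k\\ i\equiv k}}l_ic_{i-1}.
\]
Since $l_i=c_i-c_{i-2}$, this is the element $d_k$ of \eqref{dk}.

The coefficient of $e_{n-k}$ in $y$ is $\bar c_k-c_{k-1}$ for even $k$ and $\bar c_{k-1}-c_k$ for odd $k$. Therefore
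\[
(u,u)-1=\Tr c_0+\sum_{k=0}^{n-1}(-1)^k\bigl(\Nm c_k+\Nm c_{k-1}-\Tr(c_{k-1}c_k)\bigr)=Q(c).
\]
So the integral in \eqref{rec} is the one in Lemma \ref{chain}. Up to a constant, it equals $\prod_{i=2}^{n+1}\chi_i(-1)$ times the product of the factors of \eqref{euler} with $i=n+1$. This completes the induction. The same argument applied to $|\chi|$ proves absolute convergence.
\end{proof}

\subsection{Computation of the local period}
Let $\pi$ be an irreducible tempered representation of $G$, and let $\langle\,\cdot\,\rangle\colon\pi\otimes\pi^\vee\to\C$ be the canonical pairing. The local period
\[
\II(f\otimes f^*)=\int_H\langle hf\otimes f^*\rangle\,dh
\]
converges absolutely \cite{NH}.

\begin{Thm}\label{local}
Let $\vartheta\colon I(\chi)\to\pi$ and $\vartheta^*\colon I(\chi^*)\to\pi^\vee$ be ordinary stabilizations. Then $\langle(\vartheta\otimes\vartheta^*)k_\chi\rangle\neq0$ and
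\[
\frac{\II(\vartheta u_\chi\otimes\vartheta^*u_{\chi^*})}{\langle(\vartheta\otimes\vartheta^*)k_\chi\rangle}\ \doteq\ \chi(-1)^{n+1}\EE(\chi).
\]
\end{Thm}
\begin{proof}
Write $\chi_0$ for the given character and $\lambda$ for its weight. Let $\chi$ vary over the unramified twists of $\chi_0$. By Lemma \ref{open}, we may normalize the invariant integral over $B\backslash G$ to be the integral over $H$.

\emph{Step 1: the invariant pairing.} The standard intertwining operator $M\colon I(\chi)\to I(\chi^w)$ is
\[
Mf(g)=\int_{B\backslash G}\Psi_\chi(gx^{-1})f(x)\,dx.
\]
It converges in the convergent range and is rational in $\chi$. At a character with trivial stabilizer in the Weyl group it has no pole, and the space of intertwining operators is one-dimensional \cite[Section 6]{Ca}. By Lemma \ref{slopes}, this applies to $\chi_0$.

Put $\mathcal B(f\otimes f^*)=\int_{B\backslash G}Mf\cdot f^*$. In the convergent range, $\mathcal B(k_\chi)$ is the integral of $\Psi_\chi(gx^{-1})k_\chi(x,g)$. At $(x,g)=(bwk,b'k)$ this function equals $\delta_B(b)\delta_B(b')$. So $\mathcal B(k_\chi)$ is a positive constant, and by continuation the same holds at $\chi_0$. There $\langle\vartheta f\otimes\vartheta^*f^*\rangle$ is a non-zero multiple of $\mathcal B(f\otimes f^*)$. It remains to compute $\int_H\mathcal B(hu_{\chi_0}\otimes u_{\chi_0^*})\,dh$.

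\emph{Step 2: regularization.} Embed $H$ in $\GL_{2n}(F)$ using a $K_H$-stable lattice in $V_n$. Let $\|h\|\geq1$ be the largest absolute value of an entry of $h$. For $\re s$ large put
\[
Z(\chi,s)=\int_HMu_\chi(h)\|h\|^{-s}\,dh=\vol(K_H)^{-1}\int_H\mathcal B(hu_\chi\otimes u_{\chi^*})\|h\|^{-s}\,dh.
\]
This is a power series in $q^{-s}$. For $\chi=\chi_0$ it converges absolutely at $s=0$, because $\pi$ is tempered. In the convergent range we have $Mu_\chi(h)=\int_{K_H}\Psi_\chi(hk^{-1})\,dk$. By Proposition \ref{kernel}, the series then converges absolutely at $s=0$ as well, and
\begin{equation}\label{Zval}
Z(\chi,0)\doteq\chi(-1)^{n+1}\EE(\chi).
\end{equation}
The convergent range contains a non-empty open set of twists of $\chi_0$. To extend \eqref{Zval} to $\chi_0$, it is therefore enough to show that $Z$ is a rational function of $(\chi,q^{-s})$ which is regular at $(\chi_0,1)$.

\emph{Step 3: the denominators.} Define $Y_\chi$ on $BH$ by $Y_\chi(bh)=\delta_B^{1/2}\chi^*(b)$, and put $\|bh\|=\|h\|$. Then
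\[
Z(\chi,s)=\int_{B\backslash G}Mu_\chi(x)\,Y_\chi(x)\,\|x\|^{-s}\,dx.
\]
Cut the flag variety into compact open pieces on which $G\to B\backslash G$ has an algebraic section. On each piece write the section as $b(x)h(x)$ with rational maps $b$ and $h$.

We use Hironaka's theorem as in Igusa's proof of rationality \cite[Chapter 8]{Ig}. We principalize the fractional ideal generated by the entries of $h(x)$. For each $i$ and each field factor of $E$, we also principalize the ideal generated by the $F$-coordinates of $t_i(b(x))$. This reduces the integral to finitely many charts $\mathcal O^d$. On each chart $Mu_\chi$ is constant, and up to non-zero factors that are constant on the chart,
\[
Y_\chi=\prod_i\omega_i(y_i),\qquad\|x\|^{-1}=\prod_i|y_i|_F^{m_i},\qquad dx=\prod_i|y_i|_F^{\nu_i-1}dy_i.
\]
Here $\nu_i\geq1$, and $\omega_i=(\delta_B^{1/2}\chi^*)\circ\beta_i$ for a cocharacter $\beta_i$ of $T$. Hence $Z$ is rational. Apart from the poles of $M$, its denominator is a product of terms
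\[
1-\omega_i(\varpi)q^{-\nu_i-m_is}.
\]

By ordinarity, $Y_{\chi_0}P_{\lambda^*}$ takes values in $p$-adic units. The polynomial $P_{\lambda^*}$ is bounded on compact sets, so $|Y_{\chi_0}|_p$ is bounded away from zero on every chart. This forces $|\omega_i(\varpi)|_p\geq1$ at $\chi=\chi_0$. Thus $|\omega_i(\varpi)q^{-\nu_i}|_p>1$, and no denominator vanishes at $\chi=\chi_0$, $s=0$.
\end{proof}

\subsection{The algebraic part}
The representation $\mathsf V_\lambda$ is a tensor product over the embeddings $F\to\Qb\cong\C$, and we treat one factor at a time. So in this subsection $G=\GL_{n+1}(\C)\times\GL_n(\C)$, and $\U(n)$ is the compact unitary group of the basis $e_1,\dots,e_n$.

For balanced $\lambda$ write $\mathsf V_\lambda^\vee=\mathsf U_a\otimes\mathsf U_b^\vee$, where $\mathsf U_a$ and $\mathsf U_b$ have infinitesimal characters $a$ and $b$. Then $a_1>b_1>a_2>\dots>b_n>a_{n+1}$. Put
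\[
\Gamma(\lambda)=\frac{\prod_{i,j}\Gamma(|a_i-b_j|+\frac12)}{\prod_{i<j}\Gamma(a_i-a_j+1)\prod_{i<j}\Gamma(b_i-b_j+1)}.
\]

\begin{Pro}\label{arch}
For any non-zero invariant pairing on $\mathsf V_\lambda\otimes\mathsf V_{\lambda^*}$ we have
\[
\langle P_\lambda\otimes P_{\lambda^*}\rangle/\langle\kappa_\lambda\rangle\ \doteq\ \lambda(-1)^{n+1}\Gamma(\lambda).
\]
\end{Pro}
\begin{proof}
Scale the pairing so that $\kappa_\lambda$ corresponds to the identity of $\mathsf V_\lambda$. Then $\langle\kappa_\lambda\rangle=\dim\mathsf V_\lambda$. Averaging $\kappa_\lambda$ over $\U(n)$ in the first variable gives the projector onto $\mathsf V_\lambda^H$. Evaluating at $(1,1)$, we get
\begin{equation}\label{a1}
\langle P_\lambda\otimes P_{\lambda^*}\rangle^{-1}=\int_{\U(n)}\kappa_\lambda(h,1)\,dh.
\end{equation}

\emph{Step 1: the sign.} Give $\mathsf V_\lambda^\vee$ an inner product $(\,,)$ invariant under $\U(n+1)\times\U(n)$. Let $A_m\in\GL_m(\Z)$ have the columns $z_m,z_{m-2},\dots,e_{m-2},e_m$. It conjugates the upper triangular group to $B_m$. Let $x$ be the image under $(A_{n+1},A_n)$ of a unit highest weight vector.

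Let $j\in wT$ be the element with $je_i=\varepsilon_ie_i$ in both components. The adjoint of $B$ is $jBj$. So $g\mapsto(jg^{-1}x,x)$ is semi-invariant under $B\times B$, with left character $\lambda$, and is therefore proportional to $\kappa_\lambda(g,1)$.

The Gram--Schmidt process applied to the columns of $A_m$ gives vectors of squared lengths $2$, $1$ (for $e_1$) and $1/2$. The eigenvalues of $jw\in T$ on these vectors are the inverses of these numbers. Hence $jwx=\|x\|^{-2}x$, which shows that $\kappa_\lambda(g,1)=(jg^{-1}x,x)$. Since $(-1)^{n+1}j\in\U(n)\subset H$, we obtain
\begin{equation}\label{a2}
\int_{\U(n)}\kappa_\lambda(h,1)\,dh=\lambda(-1)^{n+1}\|\pr x\|^2,
\end{equation}
where $\pr$ is the orthogonal projection onto the $H$-invariants.

\emph{Step 2: change of base point.} Let $v\in\mathsf U_a$ be a unit highest weight vector. Let $v_b$ be a unit highest weight vector of $\mathsf U_b\subset\mathsf U_a$. Then
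\[
\|\pr x\|^2=|(g_1v,v_b)|^2/\dim\mathsf U_b,
\]
where $g_1=(A_nw_0)^{-1}A_{n+1}\in\GL_{n+1}(\Z)$ and $w_0\in\GL_n$ is the antidiagonal permutation matrix.

The function $g\mapsto(gv,v_b)$ is semi-invariant under the lower triangular group of $\GL_n$ on the left and the upper triangular group of $\GL_{n+1}$ on the right. So are the determinant and the $2n$ minors with columns $1,\dots,i$ and rows $1,\dots,i$ or $1,\dots,i-1,n+1$. The weights of these $2n+1$ functions form a basis of the character group. Hence $(gv,v_b)$ is a constant times a monomial in them.

The proof of Lemma \ref{open} works in every characteristic, so $g_1$ lies in the open double coset modulo every prime. Hence all these minors are $\pm1$ at $g_1$. They are also $\pm1$ at $g_0=1+\sum_{i\leq n}E_{n+1,i}$. We may therefore replace $g_1$ by $g_0$. Put $p(b)=|(g_0v,v_b)|^2$. We claim that
\begin{equation}\label{a3}
p(b)=\frac{\prod_{i<j}\Gamma(a_i-a_j)\prod_{i<j}\Gamma(b_i-b_j+1)}{\prod_{i,j}\Gamma(|a_i-b_j|+\frac12)}.
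\end{equation}
The proposition follows from \eqref{a1}--\eqref{a3} and Weyl's formula $\dim\mathsf U_a\doteq\prod_{i<j}(a_i-a_j)$.

\emph{Step 3: proof of \eqref{a3}.} Put $m_k=a_k-b_k-\frac12$. If all $m_k$ vanish, both sides equal $1$. Otherwise let $i$ be minimal with $m_i>0$, and let $b'$ arise from $b$ by increasing $b_i$ by one. Then $E_{i,n+1}v_b=Cv_{b'}$, where
\begin{equation}\label{GT}
|C|^2=m_i\prod_{k>i}(b_i-a_k+\tfrac12)\Big/\prod_{k>i}(b_i-b_k+1).
\end{equation}

To see this, pass to the general linear group on the indices $i,\dots,n+1$, so that $i=1$. We use the Gelfand--Tsetlin formula \cite[Section 2]{Mo}. In the orthonormal basis, $E_{n,n+1}$ raises the $j$-th entry of row $n$ with a coefficient whose square is
\[
-\frac{\prod_k(l_{n+1,k}-l_{n,j})\prod_k(l_{n-1,k}-l_{n,j}-1)}{\prod_{k\neq j}(l_{n,k}-l_{n,j})(l_{n,k}-l_{n,j}-1)}.
\]
Here $l_{m,k}+k$ is the $k$-th entry of row $m$. A cyclic permutation in $\GL_n$ carries $E_{1,n+1}$ to $E_{n,n+1}$. It carries $v_b$ to a basis vector with $l_{n-1,k}=l_{n,k+1}+1$. Only $j=1$ contributes, and its coefficient gives \eqref{GT}.

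The component of $g_0v$ with the same weight as $v_b$ is $\prod_k(E_{n+1,k}^{m_k}/m_k!)\,v$. Hence $p(b)/p(b')=|C|^2/m_i^2$. The right hand side of \eqref{a3} satisfies the same recursion, because $b_k=a_k-\frac12$ for $k<i$.
\end{proof}

\section{The global distribution}\label{globalsec}
From now on $E/F$ is a CM extension and $\A$ is the ring of adeles of $F$. Let $W\subset V$ be totally definite Hermitian spaces of ranks $n$ and $n+1$. Put $G=\U(V)\times\U(W)$, with $H=\U(W)$ embedded diagonally.

We assume that $G$ is quasi-split at every $v\mid p$, and we fix bases as in Lemma \ref{normal} at these places. The symbols $B$, $T$, $N$, $w$, $I(\chi)$ and $\mathsf V_\lambda$ now denote products over all $v\mid p$. Put $G_p=\prod_{v\mid p}G(F_v)$ and $X=G(F)\backslash G(\A^\infty)$.

\subsection{The Ichino--Ikeda formula}
Let $\pi$ be an irreducible space of automorphic forms on $G(\A)$. We call $\pi$ \emph{tempered} if all $\pi_v$ are tempered and $\pi$ has a generic weak base change $\Pi=\Pi_{n+1}\boxtimes\Pi_n$. Generic means that each $\Pi_m$ is an isobaric sum of distinct conjugate self-dual cuspidal representations of sign $(-1)^{m-1}$. Let $\beta(\pi)$ be the total number of summands, and write $L(s,\Pi)=L(s,\Pi_{n+1}\times\Pi_n)$.

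Fix a finite set $S$ of finite places. It should contain the places above $p$ and those at which $E$, $W$ or $V$ is ramified. A superscript $S$ on an $L$-function removes the Euler factors in $S$ and keeps the Archimedean ones. Factor the Petersson pairing on $\pi\otimes\bar\pi$ as $\prod_v\langle\,\cdot\,\rangle_v$, and let $\II_v$ be the associated local periods.

\begin{Thm}[\cite{BPLZZ}, \cite{BPCZ}]\label{II}
Let $\pi$ be tempered. Let $\Phi\in\pi$ and $\Phi^*\in\bar\pi$ be pure tensors that are spherical at the finite places outside $S$. Put $S'=S\cup\{v\mid\infty\}$. Then
\[
\int_{[H]}\Phi\int_{[H]}\Phi^*\doteq2^{-\beta(\pi)}\frac{L^{S'}(\frac12,\Pi)}{L^{S'}(1,\pi,\Ad)}\prod_{v\in S'}\II_v(\Phi_v\otimes\Phi_v^*)\prod_{v\notin S'}\langle\Phi_v\otimes\Phi_v^*\rangle_v,
\]
where $[H]=H(F)\backslash H(\A)$.
\end{Thm}

\subsection{Ordinary families}
An automorphic form $\Phi(g_\infty,g^\infty)$ is polynomial in $g_\infty$, so it extends in this variable to $G(F\otimes\C)=G(F\otimes\Qb)$. Its $p$-adic avatar
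\[
\Phi^\flat(g)=\Phi(g_p,g)
\]
is a continuous function on the compact space $X$. The map $\Phi\mapsto\Phi^\flat$ is equivariant for the diagonal action of $G_p$ on $\pi_\infty\otimes\pi_p$.

Fix a tame level $K^p$ that is hyperspecial outside $S$, and a compact open subgroup $N_0\subset N$. Let $T^+=\{t\in T\mid tN_0t^{-1}\subset N_0\}$. Choose $z\in T^+$ such that the groups $N_r=z^rN_0z^{-r}$ shrink to $\{1\}$.

\begin{Def}
Let $R$ be a profinite commutative $\Z_p$-algebra and $\bchi\colon T\to R^*$ a continuous character. An \emph{ordinary family} with character $\bchi$ is a continuous function $\bphi\colon X/K^pN_0\to R$ such that
\[
\sum_{y\in N_0/tN_0t^{-1}}yt\bphi=\bchi(t)\bphi\qquad\text{for all }t\in T^+.
\]
\end{Def}

The eigenfamilies of Hida theory \cite{Hi}, in $(2n+1)[F:\Q]$ variables, are of this form. We fix ordinary families $\bphi$ and $\bphi^*$ with characters $\bchi$ and $\bchi^*$.

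Let $v_\lambda\in\mathsf V_\lambda$ be the function that equals $1$ on $N$. Let $f_r\in I(\chi)$ be the function with support $BN_r$ that equals $1$ on $N_r$.

\begin{Def}\label{classical}
A continuous homomorphism $x\colon R\to\Qb$ is a \emph{balanced classical point} if the following hold.
\begin{enumerate}[(i)]
\item We have $\bchi_x=\lambda\delta_B^{1/2}\chi$ with $\lambda$ balanced and $\chi$ smooth.
\item There is a tempered $\pi$ with $\pi_\infty\cong\mathsf V_\lambda$, and there are stabilizations $\vartheta=\otimes\vartheta_v\colon I(\chi)\to\pi_p$ and $\vartheta^*=\otimes\vartheta_v^*\colon I(\chi^*)\to\bar\pi_p$, such that
\[
\bphi_x=(v_\lambda\otimes\vartheta f_0\otimes\varphi^p)^\flat,\qquad\bphi_x^*=(v_{\lambda^*}\otimes\vartheta^*f_0\otimes\varphi^{*p})^\flat.
\]
Here $\varphi^p=\otimes\varphi_v$ and $\varphi^{*p}=\otimes\varphi_v^*$ are pure tensors with non-zero pairing.
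\end{enumerate}
\end{Def}

The form of the vector at $p$ is no restriction. By Casselman's canonical lifting and second adjointness, every eigenvector in $\pi_p^{N_0}$ with character $\delta_B^{1/2}\chi$ has the form $\vartheta f_0$. The next lemma is the analogue of the integrality lemmas in \cite[Section 2.2]{Ge}.

\begin{Lem}\label{dist}
There is a unique continuous $R$-linear map $\mu\colon C_c(N,R)\to C(X,R)$ with
\[
\mu(\mathbf 1_{N_ry^{-1}})=\bchi(z)^{-r}yz^r\bphi\qquad(y\in N,\ r\geq0).
\]
At a balanced classical point $x$, its specialization satisfies
\[
\mu_x((vf)|_N)=(v\otimes\vartheta f\otimes\varphi^p)^\flat
\]
for all $v\in\mathsf V_\lambda$ and all $f\in I(\chi)$ supported in $BN$.
\end{Lem}
\begin{proof}
The eigenvalue equation for $t=z$ shows that the prescribed values are additive. They are $R$-valued because $\bchi(z)$ is a unit. So $\mu$ extends to continuous functions by Riemann sums.

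Write $\mathcal J(v\otimes f)=(v\otimes\vartheta f\otimes\varphi^p)^\flat$. For large $r$ we have $f=\sum_yf(y^{-1})\,yf_r$, where $y$ runs through representatives modulo $N_r$ of a fixed compact subset of $N$. Since $z^rf_0=\delta_B^{1/2}\chi(z)^rf_r$, equivariance gives
\[
\mathcal J(v\otimes yf_r)=\bchi_x(z)^{-r}yz^r\mathcal J(v_{y,r}\otimes f_0),\qquad v_{y,r}=\lambda(z)^rz^{-r}y^{-1}v.
\]
For $y'\in N$ we have $v_{y,r}(y')=v(z^ry'z^{-r}y^{-1})$. Hence $v_{y,r}$ tends to $v(y^{-1})v_\lambda$ in the finite-dimensional space $\mathsf V_\lambda$, uniformly in $y$.

Translations preserve the supremum norm, and $\bchi_x(z)$ is a unit. By the ultrametric inequality, the difference between $\mathcal J(v\otimes f)$ and the Riemann sum $\sum_y(vf)(y^{-1})\mu_x(\mathbf 1_{N_ry^{-1}})$ therefore tends to zero.
\end{proof}

\subsection{The interpolation property}
Choose compact open subgroups $K\subset G_p$ and $K_H\subset K\cap H_p$ such that $K$ and $wKw$ lie in $BN$. We take them so small that $KK^p$ acts freely on $X$. Put $K_H^p=K^p\cap H(\A^{p,\infty})$. Let $g_i$ represent $X/KK^p$, and let $h_i$ represent $H(F)\backslash H(\A^\infty)/K_HK_H^p$.

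For $b,b'\in B$, $h\in K_H$ and $k\in K$ put
\[
\mathbf u(bh)=\bchi(b),\qquad\mathbf k(bwkw,b'k)=\bchi(b)\bchi^*(b'),
\]
and extend by zero. These functions restrict to continuous functions of compact support on $N$ and $N\times N$. Let $\mu^{(2)}$ be the map of Lemma \ref{dist} for the group $G\times G$ and the family $\bphi\otimes\bphi^*$. We define elements of $R$ by
\[
\Theta=\sum_i\mu(\mathbf u)(h_i),\qquad\mathcal N=\sum_i\mu^{(2)}(\mathbf k)(g_iw,g_i).
\]
Let $\Theta^*\in R$ be defined like $\Theta$, using $\bphi^*$ and $\bchi^*$. The element $\mathcal N$ plays the role of the Petersson norm.

\begin{Thm}[Interpolation in families]\label{family}
At every balanced classical point $x$ we have $\mathcal N(x)\neq0$ and
\[
\frac{\Theta(x)\Theta^*(x)}{\mathcal N(x)}\doteq\frac{\bchi_x(-1)^{n+1}}{2^{\beta(\pi)}}\cdot\frac{L^S(\frac12,\Pi)}{L^S(1,\pi,\Ad)}\prod_{v\mid p}\EE(\chi_v)\prod_{\substack{v\in S\\ v\nmid p}}\frac{\II_v(\varphi_v\otimes\varphi_v^*)}{\langle\varphi_v\otimes\varphi_v^*\rangle_v}.
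\]
The implied constant is independent of $x$.
\end{Thm}
\begin{proof}
We have $\mathbf u_x=P_\lambda u_\chi$. By Lemma \ref{dist}, $\mu_x(\mathbf u_x)=\Phi^\flat$ for $\Phi=P_\lambda\otimes\vartheta u_\chi\otimes\varphi^p$. This form is invariant under $H(F\otimes\C)$ and under $K_HK_H^p$. Thus $\Phi^\flat(h_i)=\Phi(1,h_i)$ and
\[
\Theta(x)\doteq\int_{[H]}\Phi.
\]
The same holds for $\Theta^*$. Similarly, $\mathbf k_x$ is the translate of $\kappa_\lambda k_\chi$ by $(w,1)$. The same argument for the diagonal $G\subset G\times G$ gives
\[
\mathcal N(x)\doteq\langle\kappa_\lambda\rangle_\infty\,\langle(\vartheta\otimes\vartheta^*)k_\chi\rangle_p\prod_{v\nmid p\infty}\langle\varphi_v\otimes\varphi_v^*\rangle_v.
\]
This is non-zero by Theorem \ref{local}.

Now apply Theorem \ref{II} and divide by $\mathcal N(x)$. By Theorem \ref{local}, the places above $p$ contribute $\chi(-1)^{n+1}\prod_{v\mid p}\EE(\chi_v)$. As $P_\lambda$ is $H$-invariant, Proposition \ref{arch} shows that the Archimedean places contribute $\lambda(-1)^{n+1}\prod_{v\mid\infty}\Gamma(\lambda_v)$.

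Finally, put $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$. For $v\mid\infty$ we have
\[
\frac{L(\frac12,\Pi_v)}{L(1,\pi_v,\Ad)}\doteq\frac{\prod_{i,j}\Gamma_\C(|a_i-b_j|+\frac12)}{\prod_{i<j}\Gamma_\C(a_i-a_j+1)\prod_{i<j}\Gamma_\C(b_i-b_j+1)}.
\]
Interlacing gives $\sum_{i,j}|a_i-b_j|=\sum_{i<j}(a_i-a_j)+\sum_{i<j}(b_i-b_j)$. So the power of $2\pi$ is independent of the weight, and this quotient is $\doteq\Gamma(\lambda_v)$.
\end{proof}

\begin{Rem}
If $R$ is a domain, the sign $\bchi_x(-1)^{n+1}$ is constant. Provided there is a balanced classical point, $\Theta\Theta^*/\mathcal N$ is then an element of the fraction field of $R$ that is regular at all such points. It is the $p$-adic $L$-function of the family.
\end{Rem}

\subsection{The anticyclotomic measure}
Let $\mathcal G$ be the quotient of $\U(1)(F)\backslash\U(1)(\A^\infty)$ by the maximal compact subgroup of $\U(1)(\A^{p,\infty})$. It is a compact $p$-adic Lie group of dimension $[F:\Q]$.

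An automorphic character $\omega$ of $\U(1)(\A)$ has \emph{$p$-power conductor} if it is trivial on that compact subgroup. Then $\omega^\flat$ is a character of $\mathcal G$. Let $\pi\otimes\omega$ be the twist of $\pi$ by $g\mapsto\omega(\det g_n)$. Its base change is $\Pi\otimes\omega_E=\Pi_{n+1}\boxtimes(\Pi_n\otimes\omega_E)$.

\begin{Thm}[Anticyclotomic interpolation]\label{anti}
Let $\pi$ be tempered of balanced weight. Assume that $\pi_v$ has an ordinary stabilization for every $v\mid p$, and let $\rho_v^+$ be attached to it as in Section \ref{stab}. Assume also that $\operatorname{Hom}_{H(F_v)}(\pi_v,\C)\neq0$ for all finite $v\nmid p$.

Then there are $\Omega\in\C^*$, the ring of integers $O$ of a finite extension of $\Q_p$, and a measure $\mathcal L_p(\pi)\in O[[\mathcal G]]$ such that
\[
\int_{\mathcal G}\omega^\flat\,d\mathcal L_p(\pi)=\prod_{v\mid p}\gamma\bigl(\tfrac12,\rho_v^+\otimes\omega_{E,v},\psi_v\circ\Tr\bigr)\cdot\frac{L^{(p)}(\frac12,\Pi\otimes\omega_E)}{\Omega}
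\]
for all $\omega$ of $p$-power conductor such that $\pi\otimes\omega$ has balanced weight. This includes all such $\omega$ of finite order. Here $L^{(p)}$ is the completed $L$-function without the Euler factors above $p$.
\end{Thm}
\begin{proof}
Enlarge $S$ so that $\pi$ is unramified outside $S$, and take spherical vectors $\varphi_v$ there. Let $v\in S$ be prime to $p$.

If $v$ is not split, then $\omega_v=1$ for all $\omega$ under consideration. A distinguished tempered representation has non-zero local period \cite{BP}. So we can choose $\varphi_v$ with $\II_v(\varphi_v\otimes\bar\varphi_v)\neq0$.

If $v$ is split, the local period of $\varphi_v\otimes\bar\varphi_v$ for $\pi_v\otimes\omega_v$ is the squared absolute value of the Rankin--Selberg integral of $\varphi_v$ at the centre. This holds up to a non-zero factor independent of the unitary character $\omega_v$ \cite[Section 4]{Zh}. By \cite{JPSS} there is a vector $\varphi_v$ whose Rankin--Selberg integral equals the $L$-factor for all $s$, and hence for all unramified twists. Its local period is a fixed non-zero multiple of $L(\frac12,\Pi_v\otimes\omega_{E,v})$.

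Put $\varphi_v^*=\bar\varphi_v$. Together with the stabilizations of $\pi_p$ and $\pi_p^\vee$, these vectors define functions $\varphi,\varphi^*$ on $X$ as in Definition \ref{classical}. After scaling, they take values in some $O$. Let $R=O[[\mathcal G]]$, and write $\{\cdot\}$ for its group elements. Then
\[
\bphi(g)=\varphi(g)\{\det g_n\},\qquad\bphi^*(g)=\varphi^*(g)\{\det g_n\}^{-1}
\]
are ordinary families. Each $\omega$ in the statement defines a balanced classical point with representation $\pi\otimes\omega$.

The determinant is trivial on $N$, so the twist does not change the restriction of $\mathbf k$ to $N\times N$. It follows that $\mathcal N=\mathcal N_0\{\det w_n\}^{-1}$ with $\mathcal N_0\in O$, and $\mathcal N_0\neq0$ by Theorem \ref{family}. The sign $\bchi(-1)^{n+1}$ is independent of $\omega$, because $n(n+1)$ is even. The integer $\beta(\pi\otimes\omega)$, the adjoint $L$-function and the denominator of \eqref{euler} are also independent of $\omega$. The twist replaces $\rho_v^+$ by $\rho_v^+\otimes\omega_{E,v}$. By Theorem \ref{family}, the measure $\mathcal L_p(\pi)=\{\det w_n\}\Theta\Theta^*$ has the required property.
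\end{proof}

\begin{Cor}\label{nonvan}
Let $F=\Q$, and suppose that the right hand side in Theorem \ref{anti} is non-zero for one character $\omega_0$. Then $L(\frac12,\Pi\otimes\omega_E)\neq0$ for all but finitely many finite order characters $\omega$ of $\mathcal G$ that agree with $\omega_0^\flat$ on the torsion subgroup.
\end{Cor}
\begin{proof}
The group $\mathcal G$ is the product of a finite group and $\Z_p$. The relevant component of $\mathcal L_p(\pi)$ is a non-zero power series with bounded coefficients. By the Weierstra\ss\ preparation theorem it has finitely many zeros.
\end{proof}

\section{Examples}
Let $F=\Q$, let $p$ be inert in $E$, and let $\psi_p$ have conductor $\Z_p$. Let $A$ and $A'$ be elliptic curves over $\Q$ without complex multiplication. Assume that both have good ordinary reduction at $p$, with unit roots $\alpha$ and $\alpha'$. By Newton and Thorne \cite{NT}, $\Sym^nA$ and $\Sym^{n-1}A'$ are automorphic. Let $\Pi_{n+1}$ and $\Pi_n$ be their unitary base changes to $E$. Suppose that they descend to a representation $\pi$ of a definite group $G$ as in Section \ref{globalsec}, and that $\pi$ is distinguished at the finite places away from $p$.

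The weight of $\pi$ is trivial, hence balanced. Put $\alpha_i=\alpha$ for $i\equiv n+1\bmod2$ and $\alpha_i=\alpha'$ otherwise. The unramified characters with $\chi_1=1$ and $\chi_i(p)=(p/\alpha_i^2)^{i-1}$ define an ordinary stabilization of $\pi_p$.

Let $\omega$ have finite order, and let $\omega_{E,p}$ have conductor $p^r$ with $r\geq1$. This character is trivial on $\Q_p^*$, so its root number is $\omega_p(-1)$ by \cite{FQ}. The character $\chi_i$ is the first factor in exactly $i-1$ summands of $\rho^+_p$, and each $\det\rho_j$ is trivial. Theorem \ref{anti} therefore gives
\[
\int_{\mathcal G}\omega\,d\mathcal L_p(\pi)=\omega_p(-1)^{n(n+1)/2}\prod_{i=1}^n\Bigl(\frac{p}{\alpha_{i+1}^2}\Bigr)^{ri^2}\cdot\frac{L^{(p)}(\frac12,\Pi\otimes\omega_E)}{\Omega}.
\]
For $n=1$ this is, up to sign, the factor $p^r\alpha^{-2r}$ in the interpolation formula for the measure of Bertolini and Darmon.

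At the trivial character the Euler factor is non-zero, because all $\chi_i$ are unitary. So if $L(\frac12,\Pi)\neq0$, Corollary \ref{nonvan} applies. The central values of $\Sym^nA\times\Sym^{n-1}A'$ over $E$ are then non-zero for all but finitely many finite order twists by characters of $\mathcal G/\mathcal G_{\mathrm{tors}}\cong\Z_p$.

Finally, suppose instead that $\pi$ has trivial weight and that $\pi_p$ is the Steinberg representation. Then $\chi=\delta_B^{-1/2}$ is ordinary, and exactly $n$ summands of $\rho_p^+$ equal $|\cdot|^{-1/2}$. Each contributes a vanishing $\gamma$-factor at $\omega=1$. Hence $\mathcal L_p(\pi)$ has an exceptional zero at the trivial character.

\end{document}
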